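# SMOOTH SECANT SCROLLS OF ABELIAN VARIETIES IN EVERY DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\epsilon$ be a point of order two on a polarized abelian variety $(A,\mathcal L)$. The lines joining $x$ to $x+\epsilon$ sweep out a scroll, the image of a $\mathbf P^1$-bundle $X$. Ciliberto and Hulek determined when $X$ is embedded for a general abelian surface. We prove that, for a general $A$ of dimension $n\ge3$ and type $(1,\dots,1,d)$, this happens exactly when $d\ge 2n+5$ if $\epsilon\notin K(\mathcal L)$, and exactly when $d\ge 4n+6$ if $\epsilon\in K(\mathcal L)$. We also find the exact bound for torsion points of every order, and give bounds for the other types. For surfaces we remove the generality assumption from the theorem of Ciliberto and Hulek, and we solve their problem on cyclic scrolls.

## 0. Introduction.

On an elliptic normal quintic, the lines joining points which differ by a fixed point of order two sweep out a smooth irregular surface in $\mathbf P^4$. More generally, let $A$ be a complex abelian variety of dimension $n$, let $\mathcal L$ be an ample line bundle of type $(d_1,\dots,d_n)$, and put $r=d_1\cdots d_n$. Let $G=\langle\epsilon\rangle\subset A$ be cyclic of order $k$. The spans of the cosets of $G$ sweep out a scroll $Y\subset\mathbf P^{r-1}$. It is the image of a $\mathbf P^{k-1}$-bundle $X$ over $A/G$ under a rational map $\phi$. We ask when $\phi$ is an embedding, in which case $Y$ is smooth of dimension $n+k-1$ and irregularity $n$. Throughout, $K(\mathcal L)$ is the kernel of the polarization and
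$$h=|G\cap K(\mathcal L)|.$$

Ciliberto and Hulek [CH1] settled the case $n=k=2$ for general $A$: the condition is $r\ge7$ if $h=1$, and $r\ge10$ if $h=2$. In [CH2] they showed that $r\ge 2n+2k$ is necessary when $n\ge3$. They left open the borderline case $n=2$, $r=2k+3$, $k\ge3$. They also showed that $(2k-1)$-very ampleness of $\mathcal L$ is sufficient. For a general polarization of type $(1,\dots,1,d)$, results of Ito and Caucci [I], [Ca] guarantee this once $d\ge\sum_{i=0}^n(2k)^i$, a bound exponential in $n$.

Our main result (theorem 4.1) is that, for $n\ge 3$ and $(A,\mathcal L)$ general of type $(1,\dots,1,d)$,
$$\phi\text{ is an embedding}\iff d\ge 2k+(2n+1)h .$$
For $h=1$ the bound is $2\dim X+3$, one more than a count of parameters suggests. Our interest is in $k\ge2$, but we allow $k=1$ because the case $G\subset K(\mathcal L)$ reduces to it. For $k=1$ the question is the very ampleness of $\mathcal L$, proved for $d>2^n$ by Debarre, Hulek and Spandaw [DHS].

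For arbitrary types and $h=1$ we show that $(1-6/d_n)\,r>2n+2k-6$ is sufficient for general $A$. This is asymptotically optimal as $d_n\to\infty$. When $n\ge3$ and the type is not $(1,\dots,1,d)$, we do not obtain an exact criterion.

For surfaces our criteria are exact for all types (theorem 5.1). If $NS(A)\simeq\mathbf Z$, the condition is $r\ge2k+3h$, which solves the problem left open in [CH2]. If $k=2$, we decide the question for every abelian surface.

In §1 we translate the question into one about linear relations among values of theta functions. In §2 the odd theta functions give a necessary condition. The main argument is in §3. As in [DHS], we degenerate to an elliptic curve by expanding theta functions. However, we do not try to embed the degenerate variety. We follow a single linear relation, lowering the dimension by one at a time, and control its length by a Newton polygon argument. In §4 we draw the conclusions for $n\ge3$. In §5 we treat surfaces by Reider's method [R], using an extension of the kind studied by Yoshioka [Y].

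## 1. The projective bundle attached to a cyclic subgroup.

Our reference for abelian varieties is [LB]. Let $\pi:A\to\overline A=A/G$ be the quotient map. Following [CH1], [CH2], put
$$\mathcal E=\pi_*\mathcal L,\qquad X=\mathbf P(\mathcal E),\qquad m=\dim X=n+k-1 .$$
The map $\phi$ is defined by the sections of $H=\mathcal O_X(1)$. The bundle $\pi^*\mathcal E$ is a direct sum of $k$ translates of $\mathcal L$. Hence $kH^m=\binom mn\mathcal L^n$, that is,
$$H^m=r\,(k+1)(k+2)\cdots(k+n-1).\tag{1}$$

Write $\mathbf e(t)=\exp(2\pi\sqrt{-1}\,t)$ and $D=\operatorname{diag}(d_1,\dots,d_n)$. A symplectic basis of the period lattice identifies $A$ with $A_\tau=\mathbf C^n/(\mathbf Z^n+\tau D\mathbf Z^n)$, for some $\tau$ in the Siegel space $\mathfrak H_n$. After a translation, which does not affect our question, a basis of $H^0(\mathcal L)$ is
$$\vartheta_\mu(x)=\sum_{q\in\mu+D\mathbf Z^n}\mathbf e\big(\tfrac12\,{}^tq\tau q+{}^tqx\big),\qquad \mu\in\mathbf Z^n/D\mathbf Z^n .$$
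Let $\vartheta$ be the vector of these functions. We denote a lift of $\epsilon$ to $\mathbf C^n$ by the same letter.

**Lemma 1.1.** *The map $\phi$ is an embedding if and only if $H^0(\mathcal E)\to H^0(\mathcal E|_Z)$ is onto for every subscheme $Z\subset\overline A$ of length two. Equivalently, there is no non-trivial relation*
$$\sum_{j=0}^{k-1}\big(c_j\vartheta(x+j\epsilon)+c_j'\vartheta(x'+j\epsilon)\big)=0\quad\text{or}\quad\sum_{j=0}^{k-1}\big(c_j\vartheta(x+j\epsilon)+c_j'\partial_v\vartheta(x+j\epsilon)\big)=0,$$
*where $x,x'$ are distinct in $\overline A$ and $v\ne0$.*

*Proof.* The two relations express the failure of surjectivity for reduced and for non-reduced $Z$. We have $\phi(x,[c])=[\sum c_j\vartheta(x+j\epsilon)]$. So a base point, a pair of points with the same image, or a non-zero vector in the kernel of $d\phi$ gives a relation.

Conversely, a relation with $c'=0$ gives a base point. Any other relation of the first form gives a base point or two points with the same image. Any other relation of the second form shows that $\phi$ is undefined or ramified at $t=0$ along the arc $t\mapsto(x+tv,[c'+tc])$. $\diamondsuit$

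**Lemma 1.2.** *Let $G_0=G\cap K(\mathcal L)$, $A'=A/G_0$ and $G'=G/G_0$. Then $\mathcal L$ descends to a line bundle $\mathcal L'$ on $A'$, with $h^0(\mathcal L')=r/h$ and $G'\cap K(\mathcal L')=0$. The triple $(A,\mathcal L,G)$ gives an embedding if and only if $(A',\mathcal L',G')$ does. If $\mathcal L$ has type $(1,\dots,1,d)$, then $\mathcal L'$ has type $(1,\dots,1,d/h)$.*

*Proof.* Being cyclic, $G_0$ is isotropic in $K(\mathcal L)$. So $\mathcal L$ descends, and $K(\mathcal L')=G_0^\perp/G_0$ by [M, §1]. This gives $G'\cap K(\mathcal L')=0$ and the assertion on the type. The direct image of $\mathcal L$ on $A'$ is a direct sum of translates of $\mathcal L'$. Thus $\mathcal E$ is a direct sum of translates of the bundle attached to $(A',\mathcal L',G')$, and lemma 1.1 applies. $\diamondsuit$

**Lemma 1.3.** *If $h=1$, then $\gcd(k,d_1)=1$, and one can choose $\tau$ so that $\epsilon=\tau De_1/k$, where $e_1$ is the first basis vector.*

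*Proof.* Write the alternating form of $\mathcal L$ on the period lattice $\Lambda$ as $d_1E$, and let $\epsilon=\lambda/k$ with $\lambda\in\Lambda$. The hypothesis says that the ideal $d_1E(\lambda,\Lambda)$ is prime to $k$.

Let $a,b$ be the coordinates of $\lambda$ in the first hyperbolic plane of a symplectic basis. Then $E(\lambda,\Lambda)$ is generated by $a$, $b$ and multiples of the other coordinates. Add a multiple of $k$ to $b$ to make it non-zero. By the Chinese remainder theorem we can then add a multiple of $k$ to $a$ so that $E(\lambda,\Lambda)=\mathbf Z$. Now $\lambda$ lies in a unimodular plane for $E$. This plane splits off orthogonally, so $\lambda$ is the first vector of a symplectic basis. $\diamondsuit$

Thus the triples with given type, given $k$ and $h=1$ form an irreducible family. Being an embedding is an open condition, so one example suffices to prove it for the general triple.

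## 2. A necessary condition.

**Theorem 2.1.** *Let $n\ge2$ and $h=1$, and let $s$ be the number of even $d_i$. If $\phi$ is an embedding, then $r\ge 2m+2^s$. If moreover $n\ge3$, then*
$$r\ge 2m+2+2^s=2n+2k+2^s .$$

*Proof.* We use the normal form of lemma 1.3. The involution $\iota=-1$ acts on $\mathcal L$, hence on $\mathcal E$, $X$ and $H$. Since $\vartheta_\mu(-x)=\vartheta_{-\mu}(x)$, the space of odd sections has dimension $r^-=(r-2^s)/2$. We must show that $r^-\ge m$, and that $r^->m$ if $n\ge3$.

On the fibre of $\mathcal L$ at $(a+\tau Db)/2$, with $a,b\in\mathbf Z^n$, the involution acts by $(-1)^{{}^taDb}$. These signs add up to $2^{n+s}$ over $A[2]$. For $y\in\overline A[2]$, the trace $t(y)$ of $\iota$ on $\mathcal E_y$ is the sum of the signs over $\pi^{-1}(y)\cap A[2]$. So the mean value of $t$ is $\sigma=2^{s-n}$. If $k$ is odd, then $t=\pm1$ everywhere. If $k$ is even, then $d_1$ is odd, so $t=\pm2$ on one quarter of $\overline A[2]$ and $t=0$ elsewhere.

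The fixed scheme of $\iota$ on $X$ is smooth. As $\phi$ is an embedding, this scheme is the intersection of $X$ with the two projectivized eigenspaces. Hence the zero scheme of the odd sections is smooth, and it consists of the fixed points at which $\iota$ acts trivially on $H$. It is therefore the disjoint union of linear spaces
$$F_y\simeq\mathbf P^{p-1}\subset\mathbf P(\mathcal E_y),\qquad p=p(y)=\tfrac12\big(k+t(y)\big).$$
Not all of them are empty, since $\sigma>0$.

The normal bundle of a non-empty $F_y$ has rank $n+k-p$ and total Chern class $(1+H)^{k-p}$. The odd sections embed it as a subbundle of $\mathcal O(1)^{r^-}$. The quotient $Q$ has rank $\rho=r^--n-k+p$, and $c(Q)=(1+H)^{\rho+n}$. The vanishing of $c_{\rho+1}(Q)$ forces $\rho\ge p-1$, that is, $r^-\ge m$.

Suppose that $r^-=m$. By the excess intersection formula [F, §6.3], $H^m$ is the sum of the numbers $c_{p-1}(Q)$. Thus
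$$H^m=\sum_y\binom{p(y)+n-1}{n}=\frac{2^n}{n!}\,\Pi ,$$
where $\Pi$ is the mean value of $\prod_{i=0}^{n-1}(k+t+2i)$. The distribution of $t$ gives
$$\Pi=(m+\sigma n)\prod_{i=1}^{n-1}(k+2i-1)\quad(k\text{ odd}),$$
$$\Pi=\Big(m(m+\sigma n)-\binom{n-1}2\Big)\prod_{i=1}^{n-2}(k+2i)\quad(k\text{ even}).$$
Let $k^*$ be whichever of $k$, $k+1$ is even. Comparing with (1), we find in both cases
$$r\le 2(m+\sigma n)\prod_{i=1}^{n-2}\frac{2(k^*+2i)}{(i+2)(k^*+i)} .$$
In each factor the denominator exceeds the numerator by $i(k^*+i-2)>0$. Also $2\sigma n\le 2^s$. For $n\ge3$ we get $r<2m+2^s$, which contradicts $r^-=m$. $\diamondsuit$

## 3. Relations among theta functions and their limits.

Let $\Gamma$ be a free abelian group of finite rank. We call $J\subset\Gamma$ *convex* if it contains every $j\in\Gamma$ with $2j\in J+J$. A *shape* is a pair $(J,J')$ of finite subsets of $\Gamma$, labelled either secant or tangent. Its *length* is $N=|J|+|J'|$.

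- A *secant* shape has *weight* $N-2$. It is called convex if $J$ and $J'$ are convex.
- A *tangent* shape must satisfy $J'\subset J$, and has *weight* $N-4$. It is called convex if $J'$ is convex.

A *marking* of $A_\tau$ is a homomorphism $\gamma:\Gamma\to\mathbf C^n$ inducing an injection $\Gamma\to A_\tau$. A *relation* of secant, respectively tangent, shape $(J,J')$ is an identity
$$\sum_{j\in J}c_j\vartheta(x+\gamma(j))+\sum_{j\in J'}c'_j\vartheta(x'+\gamma(j))=0,$$
respectively
$$\sum_{j\in J}c_j\vartheta(x+\gamma(j))+\sum_{j\in J'}c'_j\partial_v\vartheta(x+\gamma(j))=0,$$
whose coefficients are not all zero. In the first case the $N$ points must be distinct in $A_\tau$. In the second we require $v\neq0$.

Let $\mathbf R(d_1,\dots,d_n;\omega)$ be the following statement:

*There are a group $\Gamma$ and a finite set of shapes in $\Gamma$ of weight at most $\omega$, all convex if $d_1=1$, such that every marked $A_\tau$ of type $(d_1,\dots,d_n)$ carries a relation of one of these shapes.*

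**Proposition 3.1.** *Let $n\ge2$.*

*(i) $\mathbf R(d_1,\dots,d_n;\omega)$ implies $\mathbf R(d_2,\dots,d_n;(\omega+2)/d_1)$.*

*(ii) Let $\epsilon=\tau De_1/k$. If $\phi$ is an embedding for no $\tau\in\mathfrak H_n$, then $\mathbf R(d_2,\dots,d_n;2k/d_1)$ holds.*

We set up the proof for (i). Part (ii) will need only small changes.

*The degeneration.* Put $\delta=d_1$ and $\Gamma^+=\Gamma\oplus\mathbf Z$. Fix a homomorphism $\beta:\Gamma\to\mathbf R$ which is injective modulo $\delta\mathbf Z$. Take any $A_{\tau'}$ of type $(d_2,\dots,d_n)$ with any marking by $\Gamma^+$, and write this marking as
$$\gamma^+(j,l)=\gamma'(j)+l\delta b .$$
We have to produce a relation on $A_{\tau'}$. For real $T\gg0$ set
$$\tau_{11}=\frac{\sqrt{-1}\,T}{\pi},\qquad \tau=\begin{pmatrix}\tau_{11}&{}^tb\\ b&\tau'\end{pmatrix},\qquad \gamma(j)=\big(\beta(j)\tau_{11},\gamma'(j)\big).$$
If $\gamma(j)$ is a period of $A_\tau$, then some $\gamma^+(j,l)$ is a period of $A_{\tau'}$, so $j=0$. Hence $\gamma$ is a marking. By hypothesis there are relations of one fixed shape $(J,J')$, of length $N$, along a sequence $T\to\infty$. All their data depend on $T$. We pass to subsequences without further mention.

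Write $x=(x_1,z)$ and $w=\mathbf e(x_1)$, and similarly for $x'$. Moving $x$ and $x'$ into the fundamental parallelepiped does not change the shape. So we may assume that $z\to z_0$, that $z'\to z_0'$, and that $\log|w|$ and $\log|w'|$ are at most $3\delta T$ in absolute value. For $\xi\in\mathbf R$ and $i\in\mathbf Z$ put
$$a_i(\xi)=e^{-T(i^2+2\xi i)}w^i,\qquad a'_i(\xi)=e^{-T(i^2+2\xi i)}w'^{\,i}.$$
Let $\theta$ be the theta vector of $A_{\tau'}$. Group the coordinates of $\vartheta$ into $\delta$ blocks according to the first component of their index, from now on denoted by $\mu\in\{0,\dots,\delta-1\}$. Block $\mu$ of $\vartheta(x+\gamma(j))$ is
$$\sum_{i\equiv\mu\ (\delta)}a_i(\beta(j))\;\theta\big(z+\gamma'(j)+ib\big).\tag{2}$$

We need a bound on the tails of such sums which survives cancellation. Let $F_i$ be either $ca_i(\xi)+c'a_i'(\xi)$ or $(c+c'i)a_i(\xi)$. On each residue class modulo $\delta$, the sequence $e^{Ti^2}F_i$ satisfies a linear recurrence of order two whose roots have modulus between $e^{-CT}$ and $e^{CT}$. Running it in both directions, we find an $R$ such that, for large $T$ and all $c,c'$,
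$$|F_i|\le e^{-Ti^2/2}\max\big(|F_\mu|,|F_{\mu+\delta}|\big)\qquad(i\equiv\mu,\ |i|>R).\tag{3}$$
Here $R$ depends only on $\delta$, on $\xi$, and on bounds for $T^{-1}\log|w|$ and $T^{-1}\log|w'|$. Fix an $R$ valid for all $\xi\in\beta(J\cup J')$.

*The three cases.* We distinguish the following possibilities.

**(a)** The shape is secant, and $z_0+\gamma'(j)+ib\ne z_0'+\gamma'(j')+i'b$ in $A_{\tau'}$ for all $j\in J$, $j'\in J'$ and $i,i'\in[-R,R]$ with $i\equiv i'\pmod\delta$.

**(b)** The shape is secant, and equality holds for some such $j,j',i,i'$. We replace $x'$ by $x'+\gamma(j'-j)+(i'-i)\tau e_1$, and $J'$ by $J'+j-j'$. After adding a further period to $x'$, which changes $\log|w'|$ by a bounded amount, we have $z_0'=z_0$. Estimate (3) still holds with a larger $R$, independent of $\tau'$ and $\gamma^+$. Now $J\cap J'\neq\emptyset$, so $x\ne x'$ in $A_\tau$. Write $z'-z=\kappa u$ with $|u|=1$ and $\kappa\ge0$. Then $\kappa\to0$.

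**(c)** The shape is tangent. Write $v=(v_1,\kappa u)$ with $|u|=1$ and $\kappa\ge0$.

In (b) and (c) we assume $u\to u_0$. Put $\theta^*(y)=\int_0^1\partial_u\theta(y+t\kappa u)\,dt$ in (b), and $\theta^*=\partial_u\theta$ in (c). In both cases $\theta^*\to\partial_{u_0}\theta$.

We cut the relation into *pieces*. In (b) and (c), the two terms indexed by an element of $J\cap J'$ together form a *double* piece. Every other term, and every term in (a), is a *single* piece. By (2), a piece with index $j$ contributes to block $\mu$ the vector
$$\sum_{i\equiv\mu}\Big(f_i\,\theta\big(z+\gamma'(j)+ib\big)+g_i\,\theta^*\big(z+\gamma'(j)+ib\big)\Big),\tag{4}$$
with $z'$ in place of $z$ for a single piece coming from $x'$. There are four *kinds* of pieces. Their coefficients, evaluated at $\xi=\beta(j)$, are as follows.

| kind | $f_i$ | $g_i$ |
|---|---|---|
| single, from $x$ | $c\,a_i(\xi)$ | $0$ |
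| single, from $x'$ | $c'a_i'(\xi)$ | $0$ |
| double, case (b) | $c\,a_i(\xi)+c'a_i'(\xi)$ | $\kappa c'a_i'(\xi)$ |
| double, case (c) | $(c+2\pi\sqrt{-1}\,v_1c'\,i)\,a_i(\xi)$ | $\kappa c'a_i(\xi)$ |

Let $\lambda_\mu$ be the largest of the numbers $|f_i|,|g_i|$ with $i\equiv\mu$, over all pieces. Put $\lambda_i=\lambda_\mu$ for $i\equiv\mu$. *Assume for now that every $\lambda_\mu$ is positive.*

*The limit spaces.* Fix a kind of piece, and put $\nu=1$ if it is single, $\nu=2$ if it is double. Let $\Xi=\beta(\Gamma)+\delta\mathbf Z$. For $\xi\in\Xi$, the sequences $(f_i/\lambda_i,\,g_i/\lambda_i)_{i\in\mathbf Z}$ given by the table form a vector space $U_T(\xi)$ as $c,c'$ vary, the $\lambda_i$ being kept fixed. It has dimension $\nu$, because $x\ne x'$ in (b) and $v\ne0$ in (c).

Take orthonormal bases of these spaces in $\ell^2$. By (3) and a diagonal argument, we may assume that for every $\xi$ in the countable group $\Xi$ they converge to a basis of a space $U(\xi)$ of finitely supported sequences. Let $S(\xi)$ be the set of $i$ for which $(f_i,g_i)$ does not vanish identically on $U(\xi)$. Let $S'(\xi)\subset S(\xi)$ be the corresponding set for $g_i$ alone.

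The *degree* of a Plücker coordinate of $U(\xi)$ is the sum of the $\nu$ indices $i$ which it involves. Let $\Sigma(\xi)$ be the set of degrees of the non-zero Plücker coordinates, and put
$$\eta(\xi)=\max\Sigma(\xi)-\min\Sigma(\xi).$$

**Lemma 3.2.** *For each kind of piece:*

*(i) the function $\eta$ has period $\delta$, and $\sum_{\xi\in\Xi/\delta\mathbf Z}\eta(\xi)\le\nu\delta$;*

*(ii) $|S(\xi)|+|S'(\xi)|\le\nu+\eta(\xi)$;*

*(iii) if $\delta=1$, there is an interval $I\subset\mathbf R$ such that $\{i:\xi+i\in I\}$ equals $S(\xi)$ for all $\xi\in\Xi$ when $\nu=1$, and equals $S'(\xi)$ for all $\xi\in\Xi$ when $\nu=2$.*

*Proof.* (i) In the basis corresponding to $c,c'$, a Plücker coordinate $P$ of $U_T(\xi)$ satisfies
$$P(\xi)=e^{-2T\xi\deg P}P(0).\tag{5}$$
It is non-zero on $U(\xi)$ exactly when $\sup_{P'}|P'(\xi)/P(\xi)|$ stays bounded as $T\to\infty$. By (5) it follows that $\max\Sigma(\xi')\le\min\Sigma(\xi)$ whenever $\xi<\xi'$.

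Next, $a_i(\xi+\delta)/a_{i+\delta}(\xi)$ is independent of $i$. The same holds for $a'$, and $\lambda_{i+\delta}=\lambda_i$. So $U(\xi+\delta)$ is $U(\xi)$ with its indices lowered by $\delta$, and $\Sigma(\xi+\delta)=\Sigma(\xi)-\nu\delta$. Assertion (i) follows by telescoping over one period.

(ii) This is clear for $\nu=1$, so let $\nu=2$. If $(f,g)\in U_T(\xi)$, then $U_T(\xi)$ contains $(g,\kappa g)$ in case (b), and $(g,0)$ in case (c). Hence $U(\xi)$ is stable under $(f,g)\mapsto(g,0)$.

If $S'\ne\emptyset$, then $U(\xi)$ has a basis $(f,g),(g,0)$. Among its Plücker coordinates are $-g_ig_{i'}$ and $f_ig_{i'}-f_{i'}g_i$. The first is non-zero for $i,i'\in S'$, and the second for $i\in S\setminus S'$, $i'\in S'$. So $\Sigma\supset S+S'$, and $\eta\ge|S|+|S'|-2$.

If $S'=\emptyset$, the functionals $f_i$, $i\in S$, are non-zero and span the dual of $U(\xi)$. Let $S_1$ index those proportional to a chosen one, and let $S_2=S\setminus S_1\neq\emptyset$. Then $\Sigma\supset S_1+S_2$, so $\eta\ge|S|-2$.

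(iii) For $\nu=1$, the condition $0\in S(\xi)$ says that the coordinate $f_0$ is non-zero on $U(\xi)$. For $\nu=2$, the condition $0\in S'(\xi)$ says the same of $f_0\wedge g_0$, by the proof of (ii). By (5), each $\log|P'/P|$ is affine in $\xi$. So the $\xi$ for which a given coordinate is non-zero on $U(\xi)$ form the intersection of $\Xi$ with an interval. Now use the shift in (i). $\diamondsuit$

*Proof of proposition 3.1.* (i) Divide block $\mu$ of the relation by $\lambda_\mu$. The normalized coefficients of the piece with index $j$ converge to an element of $U(\beta(j))$. In each block some limit coefficient has modulus one. The function $\theta$ and its first derivatives are $O(e^{C|y|^2})$, so (3) allows us to pass to the limit in (4).

For each $\mu$ we thus obtain a relation on the marked variety $A_{\tau'}$, with base points $z_0+\mu b$ and $z_0'+\mu b$. The piece with index $j$ contributes a value of $\theta$ for each $(j,l)$ with $\mu+l\delta\in S(\beta(j))$. It contributes a derivative $\partial_{u_0}\theta$ for each $(j,l)$ with $\mu+l\delta\in S'(\beta(j))$. We take these index sets as the new shape, even if some coefficients vanish.

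In case (a) the points are distinct and the new shape is secant. In cases (b) and (c) it is tangent. If $\delta=1$ it is convex, by lemma 3.2 (iii) and the convexity of the old shape. Note that $d_2=1$ implies $\delta=1$. Since $S(\beta(j))\subset[-R,R]$, the new shapes belong to a finite set independent of $\tau'$ and $\gamma^+$.

Let $N_\mu$ be the length of the shape obtained from block $\mu$. By lemma 3.2 (i) and (ii), each single kind contributes at most $\delta$ to $\sum N_\mu-N$, and the double kind at most $2\delta$. Therefore
$$\sum_\mu N_\mu\le\begin{cases}N+2\delta&\text{in case (a)},\\ N+4\delta&\text{in case (b)},\\ N+3\delta&\text{in case (c)}.\end{cases}$$
Choose $\mu$ with $N_\mu$ minimal. In (a) and (b) the new weight is at most $N/\delta\le(\omega+2)/\delta$. In (c) it is at most $(N-\delta)/\delta$, and $N\le\omega+4$, so we are done if $\delta\ge2$.

In case (c) with $\delta=1$ we must exclude $N_0=N+3$. Suppose this equality holds. Let $\eta$ refer to the double kind. Then $\sum_{j\in J'}\eta(\beta(j))=2$, and some single piece, with index $j_1\in J\setminus J'$, has $S(\beta(j_1))=\{i_1,i_1+1\}$.

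Write $\asymp$ for equality up to factors bounded away from $0$ and $\infty$. The condition on the single piece gives $|w|\asymp e^{T\xi_1}$, where $\xi_1=2\beta(j_1)+2i_1+1$. Hence $|a_i(\xi)|\asymp|a_{-i}(\xi_1-\xi)|$ for each $i$ and $\xi$. Up to the common factor $\lambda_0^{-2}$, the Plücker coordinates $f_i\wedge f_{i'}$, $f_i\wedge g_{i'}$, $g_i\wedge g_{i'}$ of the double kind have moduli
$$2\pi\,|v_1(i-i')a_ia_{i'}|,\qquad \kappa\,|a_ia_{i'}|,\qquad 0 .$$
It follows that $\Sigma(\xi_1-\xi)=-\Sigma(\xi)$. So the function $\eta\circ\beta$ on $\Gamma$ is invariant under $j\mapsto2j_1-j$. By lemma 3.2 (i) it vanishes outside $J'$. Thus $J'$ contains both $j$ and $2j_1-j$ for some $j$. Convexity gives $j_1\in J'$, a contradiction.

It remains to treat the situation where some $\lambda_\mu$ vanishes along the whole sequence. The table shows that we are then in case (b), that all single pieces are zero, that $\kappa=0$, and that $\zeta=w'/w$ satisfies $\zeta^\delta=1$. We may assume $\zeta$ constant. Since $x\ne x'$ we have $\zeta\ne1$, so $\delta\ge2$ and no convexity is required.

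Every double piece now has $f_i=c_j\,a_i(\beta(j))(1-\zeta^{i-\mu})$. The last factor is constant on each block, and is non-zero on at least $\delta/2$ blocks. These blocks of the non-trivial combination $\sum_{j\in J\cap J'}c_j\vartheta(x+\gamma(j))$ therefore vanish. Apply the construction above to this combination, which consists of at most $N/2$ single pieces of one kind. All its normalizing factors are positive, and the resulting lengths add up to at most $N/2+\delta$. So one of the vanishing blocks gives a secant relation of length at most $N/\delta+2$. Its weight is at most $N/\delta$, as required.

(ii) Take $\Gamma^+=\mathbf Z$ and any marking $\gamma^+$ of $A_{\tau'}$. Define $b$ by $\gamma^+(1)=\delta b/k$, and define $\tau$ as before. For $j\in\mathbf Z$ put $\beta(j)=j\delta/k$ and $\gamma'(j)=j\delta b/k$, so that $\gamma(j)=j\epsilon$. Lemma 1.1 supplies relations with $J=J'=\{0,\dots,k-1\}$.

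We repeat the construction with $j+kl\in\Gamma^+$ in place of $(j,l)$. This is legitimate because the $\beta(j)$, $j\in J$, are distinct modulo $\delta$, and $(j,l)\mapsto j+kl$ is a bijection $J\times\mathbf Z\to\mathbf Z$. In case (b) the replacement of $x'$ does not change its coset modulo $G$, so we may keep $J'=J$.

Hence all pieces are double in (b) and (c), and $\sum N_\mu\le2k+2\delta$ in all three cases. Some block gives a relation of weight at most $2k/\delta$. If some $\lambda_\mu$ vanishes, the argument above gives the same bound. Finally, if $\delta=1$, the sets required to be convex have the form $\{t\in\mathbf Z:t/k\in I\}$ for an interval $I$. $\diamondsuit$

## 4. The case $n\ge3$.

**Theorem 4.1.** *Let $n\ge3$, let $\mathcal L$ be of type $(1,\dots,1,d)$, let $G$ be cyclic of order $k$, and let $h=|G\cap K(\mathcal L)|$.*

*(i) If $d<2k+(2n+1)h$, then $\phi$ is never an embedding.*

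*(ii) If $d\ge 2k+(2n+1)h$ and $(A,\mathcal L)$ is general, then $\phi$ is an embedding.*

We deduce this from a sufficient condition valid for all types. Put $r_i=d_1\cdots d_i$.

**Theorem 4.2.** *Let $n\ge3$ and $h=1$. For general $(A,\mathcal L)$ of type $(d_1,\dots,d_n)$, the map $\phi$ is an embedding provided that*
$$r>2k+2(r_1+\dots+r_{n-2})+4r_{n-1}.\tag{6}$$
*In particular this holds if $(1-6/d_n)\,r>2n+2k-6$.*

*Proof.* Suppose that $\phi$ is not an embedding for the general triple. By lemma 1.3 and openness, the hypothesis of proposition 3.1 (ii) holds. Apply part (ii) once and part (i) $n-2$ times. We obtain $\mathbf R(d_n;\omega_{n-1})$, where $\omega_1=2k/d_1$ and $\omega_i=(\omega_{i-1}+2)/d_i$. Explicitly,
$$r_{n-1}\,\omega_{n-1}=2k+2(r_1+\dots+r_{n-2}).$$
On an elliptic curve, a subscheme of length less than $d_n$ imposes independent conditions on the sections of a line bundle of degree $d_n$. So every relation has length at least $d_n$, and weight at least $d_n-4$. Thus $d_n-4\le\omega_{n-1}$, which contradicts (6).

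For the last assertion, note that $r_{i+1}-1\ge2(r_i-1)$ for all $i$. Hence $r_1+\dots+r_{n-2}\le n-3+r_{n-1}$, and the right side of (6) is at most $2n+2k-6+6r/d_n$. $\diamondsuit$

*Proof of theorem 4.1.* Lemma 1.2 replaces $(d,k,h)$ by $(d/h,k/h,1)$. Generality is preserved, because isogenies of a given degree define a finite correspondence between the moduli spaces. So we may assume $h=1$. Then (i) follows from theorem 2.1. For (ii), all of $r_1,\dots,r_{n-1}$ equal $1$, and (6) reads $d>2k+2n$. $\diamondsuit$

**Remark 4.3.** Taking $k=2$ and $d=2n+5$, we obtain for each $n\ge3$ a smooth, linearly normal scroll in $\mathbf P^{2n+4}$ of dimension $n+1$, irregularity $n$ and degree $\frac12(n+1)!\,(2n+5)$.

**Remark 4.4.** For other types there is a gap between theorems 2.1 and 4.2, and the necessary condition is not always sufficient. Take the type $(1,2,\dots,2,4)$, which satisfies that condition once $2^{n-1}\ge2n+2k$. At $x=(e_1+\tau e_1)/2$ all even sections vanish. These include every $\vartheta_\mu$ whose last index $\mu_n$ is even. Translation by $e_n/2$ multiplies $\vartheta_\mu$ by $(-1)^{\mu_n}$, so $\vartheta(x+e_n/2)=-\vartheta(x)$. By lemma 1.1, $\phi$ is never an embedding.

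## 5. The case $n=2$.

**Theorem 5.1.** *Let $A$ be an abelian surface, and let $\mathcal L$ be ample of any type.*

*(i) If $NS(A)\simeq\mathbf Z$, then $\phi$ is an embedding if and only if $r\ge2k+3h$.*

*(ii) If $k=2$ and $A$ is arbitrary, then $\phi$ is an embedding if and only if $r\ge4+3h$ and $\mathcal L\cdot C>2\,|G\cap C|$ for every elliptic curve $C\subset A$ through the origin.*

Put $M=c_1(\mathcal E)$, so that $\pi^*M\equiv k\mathcal L$ and $M^2=2kr$. Slopes are taken with respect to $M$. The bundle $\mathcal E$ is slope semistable, since $\pi^*\mathcal E$ is. We use Bogomolov's inequality [HL, theorem 3.4.1]: a slope semistable torsion free sheaf of rank $\rho$ on an abelian surface satisfies $2\rho\chi\le c_1^2$.

**Lemma 5.2.** *Assume that $r\ge2k+3$ and that $\phi$ is not an embedding. Then there is a torsion free sheaf on $\overline A$ whose Harder–Narasimhan factors, in order of decreasing slope, have ranks, first Chern classes and Euler characteristics $(\rho_i,D_i,\chi_i)$, $1\le i\le t$, with $t\ge2$ and*
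$$\sum\rho_i=k+1,\quad \sum D_i=M,\quad \sum\chi_i=r-2,\quad 2\rho_i\chi_i\le D_i^2,\quad 0<\frac{M\cdot D_i}{\rho_i}\le\frac{M^2}k .$$
*If $\rho_t=1$, then $D_t$ is effective. If $\rho_1=1$, then $\mathcal L-\pi^*D_1$ is the class of an effective divisor, possibly zero.*

*Proof.* Let $\zeta\subset X$ be a subscheme of length two which fails to impose independent conditions on $|H|$. The bundle $\mathcal E$ surjects onto the direct image of $\mathcal O_\zeta(1)$. The kernel $\mathcal K$ is slope semistable, with $\chi(\mathcal K)=r-2$ and $H^1(\mathcal K)\ne0$. Serre duality gives a non-split extension
$$0\to\mathcal O_{\overline A}\to V\to\mathcal K\to0 .$$
Since $2(k+1)(r-2)>2kr$, the sheaf $V$ is not semistable. The upper bound on its slopes is clear from the extension.

Let $Q$ be a slope stable torsion free quotient of $V$ of minimal slope. It is not a quotient of $\mathcal K$, so $\mathcal O_{\overline A}\to Q$ is non-zero. If $Q$ had slope $\le0$, stability would make this map an isomorphism, and the extension would split. This proves the lower bound on the slopes and the assertion on $D_t$.

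Finally, a subsheaf of $V$ of rank one and positive slope maps non-trivially to $\mathcal E$. Its pullback therefore maps non-trivially to a translate of $\mathcal L$. $\diamondsuit$

*Proof of theorem 5.1.* In both parts the bound on $r$ is necessary by lemma 1.2 and theorem 2.1.

(i) By lemma 1.2 we may assume $h=1$. Suppose that $r\ge2k+3$ and that $\phi$ is not an embedding. Put $a=d_1$ and $b=d_2/d_1$, so that $r=a^2b$. By lemma 1.3 we have $\gcd(a,k)=1$, and $M$ has type $(d_1,kd_2)$. So $M=a\ell$, where $\ell$ generates $NS(\overline A)$ and $\ell^2=2kb$.

In lemma 5.2 write $D_i=c_i\ell$ and $u_i=a\rho_i-kc_i\ge0$. Then $\sum c_i=\sum u_i=a$. Since $0<c_i<a$ and $\gcd(a,k)=1$, every $u_i$ is positive. Bogomolov's inequality reads
$$abc_i-\chi_i\ge bc_iu_i/\rho_i>0 .$$
The integers on the left add up to $2$. Hence $t=2$ and $\rho_i\ge bc_iu_i$, that is,
$$k\ge u_i\,(ab-1/c_i)\qquad(i=1,2).$$
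If $u_1\ne u_2$, the larger is at least $(a+1)/2$, and $2k\ge(a+1)(ab-1)\ge r-1$. If $u_1=u_2=a/2$, choose $i$ with $c_i\ge a/2$ to get $2k\ge r-2$. Both contradict $r\ge 2k+3$.

(ii) Suppose that $\mathcal L\cdot C\le2|G\cap C|$ for some elliptic curve $C$ through the origin. We can choose two distinct cosets of $G\cap C$ in $C$ whose union $W$ satisfies $H^1(\mathcal L|_C(-W))\ne0$. If the inequality is strict any choice works, and otherwise we take $W$ in the linear system of $\mathcal L|_C$. By lemma 1.1, $\phi$ is not an embedding.

Conversely, assume the stated conditions. Since $M\cdot\overline C=\mathcal L\cdot\pi^*\overline C$, every elliptic curve $\overline C\subset\overline A$ has $M\cdot\overline C\ge5$.

If $h=2$, then $M\equiv2\mathcal L'$ and $\mathcal L'^2=r\ge10$. By Reider's theorem [R], an ample line bundle of self-intersection at least $10$ on an abelian surface is very ample unless it has degree at most $2$ on an elliptic curve. So $\mathcal L'$ is very ample, and lemma 1.2 concludes.

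Let $h=1$, so that $M^2=4r\ge28$. The intersection form is even, so the Hodge index theorem gives
$$B\in NS(\overline A),\quad|M\cdot B|\le7\ \Longrightarrow\ B^2\le0.\tag{7}$$
An irreducible curve of self-intersection $\le 0$ on $\overline A$ is elliptic. Hence every non-zero effective divisor has $M$-degree at least $5$.

Suppose that $\phi$ is not an embedding. Lemma 5.2 gives
$$\tfrac12M^2-4\le\sum D_i^2/\rho_i.\tag{8}$$
If $\rho_1=1$, put $N=M-2D_1=\pi_*(\mathcal L-\pi^*D_1)$. This class is effective. It is non-zero, since $\mathcal L\equiv\pi^*D_1$ would imply $\epsilon\in K(\mathcal L)$. Thus $M\cdot N\ge5$.

Assume first that the ranks are $(1,2)$. Then (8) reads $M^2+2M\cdot N\le32+3N^2$. The ordering of the slopes gives $M\cdot N<M^2/3$, so $3N^2<M\cdot N$ by the index theorem. We get $M^2+M\cdot N<32$, whereas the left side is at least $33$.

Otherwise the ranks are $(2,1)$ or $(1,1,1)$. Put $B=D_t$ and $c=M\cdot B$, so that $5\le c<M^2/3$. Put $\Delta=0$ in the first case, and $\Delta=D_1-D_2=B-N$ in the second. Then $0\le M\cdot\Delta\le c-5$, and (8) reads
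$$c\le4+\tfrac32B^2+\tfrac12\Delta^2 .$$
By the index theorem $B^2$ and $\Delta^2$ are both less than $c/3$, so $c<12$. Then $\Delta^2\le0$ by (7), which gives $c<8$. Now $B^2\le0$ by (7), which gives $c\le4$, a contradiction. $\diamondsuit$

We can now answer the problem on cyclic scrolls posed at the end of [CH2].

**Corollary 5.3.** *Let $A$ be an abelian surface with $NS(A)\simeq\mathbf Z$, and let $r=2k+3$. Then $\phi$ is an embedding if and only if $G\cap K(\mathcal L)=0$, which is automatic when $3\nmid k$. For every $k\ge2$ this yields smooth scrolls in $\mathbf P^{2k+2}$ of dimension $k+1$, degree $(k+1)(2k+3)$ and irregularity $2$.*

*Proof.* The criterion is theorem 5.1 (i), and $h$ divides $\gcd(k,r)=\gcd(k,3)$. For the type $(1,2k+3)$, the point $\epsilon=\tau e_1/k$ always gives $h=1$. The degree is given by (1). $\diamondsuit$
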